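# Automorphic induction and base change for arbitrary quartic extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K/F$ be any quartic extension of number fields. We prove that every Hecke character of $K$ has an automorphic induction to $\mathrm{GL}_4(\mathbb A_F)$, and that every cuspidal representation of $\mathrm{GL}_2(\mathbb A_F)$ or $\mathrm{GL}_3(\mathbb A_F)$ has a base change to $K$. These transfers agree with the local Langlands correspondence at every place. The new case is the generic one, in which the Galois closure has group $S_4$. We deduce the strong Artin conjecture for all irreducible four-dimensional representations with solvable image, apart from two primitive types. We also obtain base change for $\mathrm{GL}_2$ along non-normal extensions of arbitrarily large degree that have no intermediate fields.

## 1. Introduction

Let $K/F$ be an extension of number fields of degree $d$. Write $\operatorname{rec}$ for the local Langlands correspondence. Functoriality predicts the following two statements.

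* $\mathrm{AI}(K/F)$: for every Hecke character $\chi$ of $K$, there is an isobaric automorphic representation $\Pi$ of $\mathrm{GL}_d(\mathbb A_F)$ with $\operatorname{rec}(\Pi_v)=\bigoplus_{w\mid v}\operatorname{Ind}_{K_w}^{F_v}\chi_w$ for all places $v$.
* $\mathrm{BC}_n(K/F)$: for every cuspidal representation $\pi$ of $\mathrm{GL}_n(\mathbb A_F)$, there is an isobaric automorphic representation $\Pi$ of $\mathrm{GL}_n(\mathbb A_K)$ such that $\operatorname{rec}(\Pi_w)$ is the restriction of $\operatorname{rec}(\pi_v)$ for all $w\mid v$.

### Previous results

For cyclic extensions of prime degree, and hence for towers of them, both statements are due to Langlands [La1] and Arthur–Clozel [AC]. For non-normal cubic extensions, Jacquet, Piatetski-Shapiro and Shalika proved $\mathrm{AI}$ in 1979 and deduced base change from it by a converse theorem [JPSS1, JPSS2].

A quartic extension is either a tower of quadratic extensions or has Galois closure with group $A_4$ or $S_4$. In the $A_4$ case, Martin [Ma2] used Kim's exterior square transfer to induce a special class of characters of finite order. Wang [Wa] recently proved $\mathrm{AI}$, $\mathrm{BC}_2$ and $\mathrm{BC}_3$ for all $A_4$-quartic extensions. He applied this, together with Gan's adjoint lift [Ga], to three-dimensional Artin representations. To my knowledge the $S_4$ case has remained open.

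Modularity lifting gives further cases of base change for holomorphic forms and totally real fields [Di]. It does not apply to general cusp forms or general number fields.

### New results

**Theorem A.** $\mathrm{AI}(K/F)$ holds for every quartic extension $K/F$. The automorphic induction of $\chi$ is cuspidal if and only if $\operatorname{Ind}_{W_K}^{W_F}\chi$ is irreducible.

**Theorem B.** $\mathrm{BC}_2(K/F)$ and $\mathrm{BC}_3(K/F)$ hold for every quartic extension $K/F$.

Here are two immediate consequences. First, let $\pi$ be cuspidal on $\mathrm{GL}_n(\mathbb A_F)$, with $n$ arbitrary. Then $L(s,\pi_K\otimes\chi)$ is the Rankin–Selberg $L$-function of $\pi$ and the induction of $\chi$. It therefore has meromorphic continuation and a functional equation, and it is entire if $n\ge5$. Second, by [BCDT], every elliptic curve over $\mathbb Q$ is automorphic over every quartic field, of any signature.

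Theorem A shows that every monomial four-dimensional Artin representation is automorphic, including those with image $\mu_m\wr S_4$. Combining it with theorems of Ramakrishnan [Ra] and Martin [Ma1] gives the following.

**Theorem C.** Let $\rho:\operatorname{Gal}(\overline F/F)\to\mathrm{GL}_4(\mathbb C)$ be irreducible with solvable image. Then $\rho$ agrees at almost all places with a cuspidal representation of $\mathrm{GL}_4(\mathbb A_F)$, except possibly when $\rho$ is primitive with projective image $C_2^4.D_{10}$ or $C_2^4.F_{20}$, of order $160$ or $320$.

The method also goes beyond degree four. Call a finite solvable group $G$ *admissible* if the following holds for every chief factor $V$ of $G$, viewed as a vector space over $\mathbb F_p$: every eigenvalue $\lambda\in\overline{\mathbb F}_p$ of every $g\in G$ on $V$ satisfies
$$\lambda^6=1\quad\text{if }p\in\{2,3\},\qquad\qquad \lambda=1\quad\text{if }p\ge5 .$$

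**Theorem D.** If $K$ lies in a Galois extension of $F$ with admissible Galois group, then $\mathrm{BC}_2(K/F)$ holds.

All finite groups of exponent $6$ are admissible. Theorem D also covers non-normal extensions of degree $4^{2^r}$ with no intermediate fields, for every $r$ (see §7).

I do not settle the two exceptional types in Theorem C, or quartic base change for $\mathrm{GL}_n$ with $n\ge4$.

### Method

Asgari and Raghuram [AR] showed that the isobaric summands of $\wedge^2\pi$ are governed by the symmetries of $\pi$. On the Galois side, as in Kable's theorem in [AR], they can be read from the quadratic form on $\wedge^2\mathbb C^4$. In §4 we use this form to show that every summand of a certain $\wedge^2\pi$ has a cubic self-twist. This gives a short proof of the $A_4$ case. That case is Wang's theorem, and the outline of its proof is that of [Ma2, Wa].

To pass from $A_4$ to $S_4$, one would like to imitate Tunnell's passage from tetrahedral to octahedral representations [Tu]. Applied to $\operatorname{Ind}\chi$, this requires non-normal cubic base change for $\mathrm{GL}_4$, which is not known.

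The new step is to use converse theorems in both directions. They exchange induction to $\mathrm{GL}_4$ over $F$ with base change for $\mathrm{GL}_2$ to $K$. Over $K$ the Galois closure has group $S_3$, so Tunnell's argument can be run there, and it needs cubic base change only for $\mathrm{GL}_2$. The chain of implications is
$$\mathrm{AI}\text{ for }A_4\ \Longrightarrow\ \mathrm{BC}_2\text{ for }A_4\ \Longrightarrow\ \mathrm{BC}_2\text{ for }S_4\ \Longrightarrow\ \mathrm{AI}\text{ for }S_4\ \Longrightarrow\ \mathrm{BC}_3\text{ for }S_4 .$$

## 2. Notation and quoted results

After twisting, we may take all Hecke characters, cuspidal representations and representations of global Weil groups to be unitary, and we do so.

Let $k$ be a number field. Put $\mathcal L_{k_v}=W_{k_v}$ for archimedean $v$, and $\mathcal L_{k_v}=W_{k_v}\times\mathrm{SU}(2)$ for finite $v$. A *family* of rank $n$ over $k$ is a collection $\phi=(\phi_v)$, indexed by **all** places, of isomorphism classes of continuous semisimple $n$-dimensional representations of $\mathcal L_{k_v}$.

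Sums, tensor products, exterior powers, restriction $\phi\mapsto\phi_M$ to a finite extension $M$, and induction are defined place by place. So are the completed $L$-function and the $\varepsilon$-factor.

A representation of $W_k$ defines a family, and so does an isobaric representation. We use the same letter for the object and its family. A family is *automorphic* if it comes from an isobaric sum of unitary cuspidal representations, and *cuspidal* if it comes from a cuspidal one. Thus $\pi_M$ always makes sense as a family, and base change asserts that it is automorphic.

We use the following published results.

**(F1) Uniqueness** [JS, Sh, Ta]. Two isobaric representations that agree at almost all places have the same cuspidal summands, with the same real exponents. If $\pi$ is a sum of distinct unitary cuspidal representations with multiplicities $m_i$, then the partial $L$-function $L^S(s,\pi\times\pi^\vee)$ has a pole of order $\sum m_i^2$ at $s=1$. For unitary representations $r,r'$ of $W_k$, the pole of $L^S(s,r\otimes r'^\vee)$ at $s=1$ has order $\dim\operatorname{Hom}(r,r')$.

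Consequently $r$ is determined by its family. If $r$ is automorphic, it is cuspidal exactly when it is irreducible.

**(F2) Cyclic base change** [AC, Ch. 3; HT, Lemma VII.2.6; He2]. Let $E/k$ be cyclic of prime degree, and let $\delta$ generate the character group of $\operatorname{Gal}(E/k)$.

1. Restriction to $E$ and induction from $E$ preserve automorphy.
2. For cuspidal $\pi$ over $k$, the family $\pi_E$ is cuspidal if and only if $\pi\otimes\delta\ne\pi$. If $\pi\otimes\delta=\pi$, then $\pi$ is induced from a cuspidal representation over $E$.
3. A $\operatorname{Gal}(E/k)$-invariant cuspidal representation over $E$ equals $\pi_E$ for some cuspidal $\pi$. This $\pi$ is unique up to twisting by powers of $\delta$.

In particular, restriction along a solvable Galois extension preserves automorphy. If such a restriction of an automorphic family is cuspidal, then the family itself is cuspidal.

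**(F3) Langlands–Tunnell** [JL, §12; La1; Tu]. Every two-dimensional representation of $W_k$ with solvable image is automorphic.

**(F4) Exterior square** [Ki, Theorem A; He1]. If $\pi$ is cuspidal of rank $4$, then $\wedge^2\pi$ is automorphic. Henniart's paper supplies the local compatibility at the places left open by Kim.

**(F5) Rankin–Selberg theory** [JPSS3, MW, GS]. Call a completed $L$-function *nice* if it and its dual are entire, are bounded in vertical strips, and satisfy the standard functional equation. For cuspidal $\pi$ and $\pi'$, the function $L(s,\pi\times\pi')$ is nice unless $\pi'=\pi^\vee\otimes|\cdot|^{it}$ for some real $t$.

**(F6) Converse theorem** [CPS1, CPS2]. Let $n\ge2$. Let $\Pi=\bigotimes\Pi_v$ be an irreducible admissible representation of $\mathrm{GL}_n(\mathbb A_k)$ with generic local components. Assume that its central character is a Hecke character and that its Euler product converges in a right half-plane.

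Let $S$ be a finite set of finite places and $\eta$ a Hecke character. Suppose $L(s,\Pi\times(\tau\otimes\eta))$ is nice for every cuspidal $\tau$ of rank at most $\max(1,n-2)$ that is unramified at the places in $S$. Then some irreducible automorphic representation $\Pi'$ satisfies $\Pi'_v\cong\Pi_v$ for all $v\notin S$. (The version with $\eta$ follows by applying the usual statement to $\Pi\otimes\eta$.)

Finally, let $\pi$ be cuspidal over $F$ and let $\chi$ be a Hecke character of $K$. Then
$$L(s,\pi_K\otimes\chi)=L(s,\pi\otimes\operatorname{Ind}_K^F\chi),\qquad \varepsilon(s,\pi_K\otimes\chi)=\varepsilon(s,\pi\otimes\operatorname{Ind}_K^F\chi). \tag{1}$$
This follows from the projection formula and the inductivity of local factors, because the product of the local Langlands constants is $1$ [Ta].

## 3. Exchanging induction and base change

**Lemma 1.** Let $\phi$ be a family of rank $n\ge2$ over $k$. Assume that $\phi$ is either induced from a Hecke character of an extension of $k$, or restricted from a cuspidal representation over a subfield of $k$. Suppose that:

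1. $\phi_N$ is automorphic for some solvable Galois extension $N/k$;
2. the niceness hypothesis of (F6) holds for $\phi$ with two pairs $(S_1,\eta_1)$ and $(S_2,\eta_2)$, where $S_1\cap S_2=\varnothing$.

Then $\phi$ is automorphic.

*Proof.* The real exponents of each $\phi_v$ lie in $(-\frac12,\frac12)$. In the induced case they are zero. In the restricted case this is the Jacquet–Shalika bound, since restriction does not change exponents. So the standard module attached to $\phi_v$ is irreducible and generic. Also, $\det\phi$ is a Hecke character and the Euler product converges in a half-plane.

By (F6) there is an automorphic representation $\Pi'$ with parameter $\phi_v$ for every $v\notin S_1$. By [La2], it is a subquotient of a representation induced from $\bigotimes_i\sigma_i|\cdot|^{t_i}$, with $\sigma_i$ unitary cuspidal and $t_i$ real.

The isobaric sum of the $(\sigma_i)_N|\cdot|^{t_i}$ agrees with $\phi_N$ at almost all places. By (F1), all $t_i$ vanish. Parabolic induction of unitary generic representations of general linear groups is irreducible, so $\Pi'=\boxplus_i\sigma_i$.

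The same argument applies to $S_2$, and by (F1) it gives the same isobaric sum. That sum therefore has parameter $\phi_v$ at every place. ∎

The next proposition follows the method of [JPSS1, JPSS2]. Its cubic case is known.

**Proposition 2.** Let $K/F$ have degree $d\in\{3,4\}$.

(a) $\mathrm{AI}(K/F)$ implies $\mathrm{BC}_2(K/F)$ and $\mathrm{BC}_3(K/F)$.

(b) If $d=3$, then $\mathrm{AI}(K/F)$ holds. If $d=4$, then $\mathrm{BC}_2(K/F)$ implies $\mathrm{AI}(K/F)$.

*Proof.* Let $N$ be the Galois closure of $K/F$. It is solvable and Galois over both $F$ and $K$.

(a) Let $\pi$ be cuspidal of rank $2$ or $3$ over $F$, and put $\phi=\pi_K$. Then $\phi_N=\pi_N$ is automorphic.

Choose a finite place $v_0$ that splits completely in $K$ and at which $\pi$ is unramified. Let $S$ be the set of places of $K$ above $v_0$. Let $\eta$ be a Hecke character of $K$ ramified at every place of $S$.

Let $\chi$ be a Hecke character of $K$ unramified at the places in $S$. By hypothesis, $\operatorname{Ind}_K^F(\chi\eta)=\boxplus_j\sigma_j$ with each $\sigma_j$ cuspidal. Its parameter at $v_0$ is a sum of ramified characters. So every $\sigma_j$ is ramified at $v_0$, and none is of the form $\pi^\vee\otimes|\cdot|^{it}$. By (1) and (F5), the function
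$$L(s,\phi\otimes\chi\eta)=\prod_jL(s,\pi\times\sigma_j)$$
is nice. Apply Lemma 1 with two choices of $v_0$.

(b) Put $\phi=\operatorname{Ind}_K^F\chi$. Then $\phi_N$ is a sum of Hecke characters.

Choose a finite place $v_0$ that splits completely in $K$ and above which $\chi$ is unramified. Put $S=\{v_0\}$, and let $\eta$ be a Hecke character of $F$ ramified at $v_0$.

Let $\tau$ be cuspidal over $F$, of rank at most $d-2$, and unramified at $v_0$. The family $\tau_K$ is automorphic: this is trivial in rank one and is the hypothesis in rank two. At a place above $v_0$, the parameter of $\tau_K\otimes\chi\eta_K$ is a sum of ramified characters. So this isobaric sum has no summand $|\cdot|^{it}$. Hence
$$L(s,\phi\otimes\tau\otimes\eta)=L(s,\tau_K\otimes\chi\eta_K)$$
is nice. Again apply Lemma 1 with two choices of $v_0$. ∎

## 4. The exterior square and the group $A_4$

**Lemma 3.** If $U$ is an irreducible four-dimensional unitary representation of a group $\Gamma$, then $\wedge^2U$ is multiplicity-free.

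*Proof.* The wedge product defines a nondegenerate symmetric bilinear form on $X=\wedge^2U$, and $\Gamma$ acts by similitudes. The isomorphism $\mathfrak{sl}(U)\cong\mathfrak{so}(X)$ is $\Gamma$-equivariant. By Schur's lemma, $\mathfrak{so}(X)^\Gamma=0$.

The adjoint map $T\mapsto T^*$ for this form preserves $\operatorname{End}_\Gamma(X)$. For $T$ in this algebra, $T-T^*$ lies in $\mathfrak{so}(X)^\Gamma$, so $T=T^*$. Taking adjoints reverses products, so $\operatorname{End}_\Gamma(X)$ is commutative. Since $X$ is semisimple, it is multiplicity-free. ∎

**Lemma 4.** Let $\zeta$ be a primitive cube root of unity. Let $A,B\in\mathrm{GL}_4(\mathbb C)$, where $B$ has eigenvalues $a,b,b\zeta,b\zeta^2$. Suppose that:

* $A^3$ and $B^3$ have the same multiset of eigenvalues;
* $\det A=\det B$;
* the multiset of eigenvalues of $\wedge^2A$ is stable under multiplication by $\zeta$.

Then $A$ and $B$ have the same multiset of eigenvalues.

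*Proof.* Number the eigenvalues of $A$ so that $x_0^3=a^3$ and $x_1^3=x_2^3=x_3^3=b^3$. By the determinant condition, it suffices to show that $b$, $b\zeta$ and $b\zeta^2$ all occur among them.

Suppose $a^3\ne b^3$. The eigenvalues of $\wedge^2A$ with cube $b^6$ are exactly $x_1x_2$, $x_1x_3$ and $x_2x_3$. They form a $\zeta$-stable multiset, so they are distinct. Hence $x_1,x_2,x_3$ are distinct, as required.

Suppose $a^3=b^3$. All $x_i$ lie in $\{b,b\zeta,b\zeta^2\}$. By $\zeta$-stability, each of $b^2,b^2\zeta,b^2\zeta^2$ occurs exactly twice among the six products $x_ix_j$. If the $x_i$ took at most two values, their multiplicities would be $(4,0)$, $(3,1)$ or $(2,2)$. In each case some product would occur at least three times. So all three values occur. ∎

**Proposition 5** (Wang [Wa]). If $K/F$ is quartic and its Galois closure $N$ has group $A_4$, then $\mathrm{AI}(K/F)$ and $\mathrm{BC}_2(K/F)$ hold.

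*Proof.* By Proposition 2(a), it suffices to prove $\mathrm{AI}(K/F)$. Let $E\subset N$ be the cyclic cubic extension of $F$, and let $\delta$ be a nontrivial character of $\operatorname{Gal}(E/F)$. Put $\rho=\operatorname{Ind}_K^F\chi$. Its space is a sum of four lines $\ell_1,\dots,\ell_4$, which $W_F$ permutes through $A_4$. In particular, $\rho$ has solvable image.

*The reducible case.* If $\rho$ contains a character $\mu$, then $\chi=\mu_K$ by Frobenius reciprocity. Thus
$$\rho=\mu\otimes\operatorname{Ind}_K^F1=\mu\oplus\operatorname{Ind}_E^F(\mu_E\,\epsilon),$$
where $\epsilon$ is a nontrivial character of $\operatorname{Gal}(N/E)$. This is automorphic by (F2). If $\rho$ is a sum of two two-dimensional representations, it is automorphic by (F3).

*Descent.* Now assume that $\rho$ is irreducible. Since $3\nmid4$, Clifford theory shows that $\rho_E$ is irreducible. We have $\rho_E=\operatorname{Ind}_N^E\chi_N$, and $N/E$ is biquadratic. So $\rho_E$ is cuspidal by (F1) and (F2). It is Galois invariant, so $\rho_E=\pi_E$ for some cuspidal $\pi$ over $F$.

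The characters $\det\pi$ and $\det\rho$ differ by a power of $\delta$. Since $\delta^4=\delta$, we may twist $\pi$ by a power of $\delta$ to arrange that $\det\pi=\det\rho$.

*The summands of $\wedge^2\pi$.* The three partitions $\{i,j\}\sqcup\{k,l\}$ of $\{1,2,3,4\}$ give $W_E$-stable planes $(\ell_i\wedge\ell_j)\oplus(\ell_k\wedge\ell_l)$. Thus
$$\wedge^2\rho_E=\sigma_1\oplus\sigma_2\oplus\sigma_3,$$
and $\operatorname{Gal}(E/F)$ permutes the $\sigma_i$ cyclically. By Lemma 3, no two of them have a common constituent. So no irreducible constituent of $\wedge^2\rho_E$ is Galois invariant.

These constituents are cuspidal by (F1) and (F3). They are therefore the cuspidal summands of $(\wedge^2\pi)_E$.

By (F4), $\wedge^2\pi$ is automorphic. Let $\Sigma$ be one of its cuspidal summands. If $\Sigma\otimes\delta\ne\Sigma$, then $\Sigma_E$ would be a Galois invariant cuspidal summand of $(\wedge^2\pi)_E$, which we have just excluded. Hence
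$$(\wedge^2\pi)\otimes\delta=\wedge^2\pi. \tag{2}$$

*Local comparison.* Fix a place $v$, and put $\phi_v=\operatorname{rec}(\pi_v)$. Since $\pi_E=\rho_E$, the parameter $\phi_v$ is trivial on $\mathrm{SU}(2)$. For $g\in W_{F_v}$, put $A=\phi_v(g)$ and $B=\rho(g)$.

If $\delta(g)=1$, then $\operatorname{tr}A=\operatorname{tr}B$, because $\pi_E=\rho_E$.

If $\delta(g)\ne1$, then $g$ fixes one of the four lines and permutes the other three cyclically. So $B$ has eigenvalues $a,b,b\zeta,b\zeta^2$. The three hypotheses of Lemma 4 follow, in order, from $\delta(g^3)=1$, from $\det\pi=\det\rho$, and from (2). Again $\operatorname{tr}A=\operatorname{tr}B$.

Semisimple representations with equal traces are isomorphic. Hence $\pi=\rho$ as families. ∎

## 5. Patching base changes for $\mathrm{GL}_2$

We first treat cusp forms that become non-cuspidal after solvable base change.

**Lemma 6.** Let $N/F$ be solvable Galois, and let $\tau$ be cuspidal of rank $2$ over $F$. If $\tau_N$ is not cuspidal, then $\tau_K$ is automorphic for every finite extension $K/F$.

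*Proof.* Say that a family of rank two over $k$ has *solvable type* if it comes from a representation of $W_k$ with solvable image. This property is preserved by restriction. By (F3), it suffices to show that $\tau$ has solvable type.

The family $\tau_N$ is a sum of two Hecke characters, so it has solvable type. We descend through a tower of cyclic extensions of prime degree. Let $E/k$ be one step, and let $\sigma$ be automorphic of rank two over $k$. Suppose $\sigma_E$ comes from a representation $r$ of $W_E$ with solvable image. We show that $\sigma$ has solvable type.

If $\sigma$ is not cuspidal, it is a sum of characters. If $\sigma$ is cuspidal and $\sigma_E$ is not, then $\sigma$ is induced from a character, by (F2). In both cases we are done.

Suppose $\sigma_E$ is cuspidal. By (F1), $r$ is irreducible and Galois invariant. Since $E/k$ is cyclic, $r$ extends to a unitary representation $\tilde r$ of $W_k$, which again has solvable image. By (F3) and (F1), $\tilde r$ is cuspidal. By (F2), $\sigma$ is a twist of $\tilde r$ by a character. ∎

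**Lemma 7.** Let $N/K$ be finite Galois, and let $\phi,\phi'$ be families over $K$. Suppose that $\phi_{N^C}=\phi'_{N^C}$ for every cyclic subgroup $C$ of $\operatorname{Gal}(N/K)$. Then $\phi=\phi'$.

*Proof.* Fix a place $w$ of $K$ and a $K$-embedding of $N$ into $\overline{K_w}$. Let $g\in\mathcal L_{K_w}$, and let $C$ be the subgroup generated by its image in $\operatorname{Gal}(N/K)$. Put $M=N^C$, and let $u$ be the place of $M$ given by the embedding. Then $g\in\mathcal L_{M_u}$, so $\operatorname{tr}\phi_w(g)=\operatorname{tr}\phi'_w(g)$. As $g$ was arbitrary, $\phi_w\cong\phi'_w$. ∎

The next proposition adapts Tunnell's argument [Tu]. The role of the Galois representation is played by the family $\tau_K$.

**Proposition 8.** Let $N/F$ be solvable Galois, and let $F\subset K\subset N$. Assume that $H=\operatorname{Gal}(N/K)$ is neither cyclic nor a $2$-group. Suppose that $\mathrm{BC}_2(M/F)$ and $\mathrm{BC}_2(M/K)$ hold for every field $M$ with $K\subsetneq M\subseteq N$. Then $\mathrm{BC}_2(K/F)$ holds.

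*Proof.* Let $\tau$ be cuspidal of rank $2$ over $F$. By Lemma 6, we may assume that $\tau_N$ is cuspidal. For $K\subsetneq M\subseteq N$, the family $\tau_M$ is automorphic by hypothesis, and it is cuspidal because $\tau_N$ is.

*Step 1: a candidate.* Choose a normal subgroup $H_0\subset H$ of prime index $\ell$, and put $K_0=N^{H_0}$. Let $X$ be the character group of $H/H_0$.

The cuspidal representation $\tau_{K_0}$ is $\operatorname{Gal}(K_0/K)$-invariant, since its family is restricted from $K$. By (F2), there is a cuspidal $\Pi$ over $K$ with
$$\Pi_{K_0}=\tau_{K_0}. \tag{3}$$
We remain free to twist $\Pi$ by an element of $X$.

*Step 2: the discrepancies.* Let $P$ be a proper subgroup of $H$, and put $M=N^P$. The family $\Pi_M$ is automorphic by hypothesis. It is cuspidal because $\Pi_N=\tau_N$ is.

By (3), $\Pi_M$ and $\tau_M$ have the same restriction to $MK_0$, and this restriction is cuspidal. The extension $MK_0/M$ is cyclic of degree $1$ or $\ell$, with group $P/(P\cap H_0)$. By (F2), there is a character $\epsilon_P$ of this group such that
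$$\Pi_M=\tau_M\otimes\epsilon_P. \tag{4}$$

The character $\epsilon_P$ is unique: a nontrivial self-twist of $\tau_M$ by such a character would make $\tau_{MK_0}$ non-cuspidal. Uniqueness gives three properties.

* If $Q\subset P$, then $\epsilon_Q=\epsilon_P|_Q$. This follows by restricting (4) to $N^Q$.
* If $\epsilon_P=1$, then $\epsilon_{hPh^{-1}}=1$ for all $h\in H$. Indeed, the $K$-isomorphism $h:M\to hM$ carries $\Pi_M$ to $\Pi_{hM}$ and $\tau_M$ to $\tau_{hM}$.
* Twisting $\Pi$ by $\xi\in X$ multiplies each $\epsilon_P$ by $\xi|_P$.

*Step 3: removing the discrepancies.* Every cyclic subgroup $C$ of $H$ is proper. We claim that $\Pi$ can be chosen so that $\epsilon_C=1$ for all such $C$.

Suppose $\ell$ is odd. By (3), the Hecke characters $\det\Pi$ and $(\det\tau)_K$ differ by an element of $X$. Squaring is bijective on $X$, so we may twist $\Pi$ to make them equal. Taking determinants in (4) then gives $\epsilon_P^2=1$. As $\epsilon_P^\ell=1$, we get $\epsilon_P=1$ for every proper $P$.

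Suppose $\ell=2$. A Sylow $2$-subgroup $P_2$ is proper in $H$ and maps onto $H/H_0$. So we may twist $\Pi$ to make $\epsilon_{P_2}=1$. By the first two properties and Sylow's theorem, $\epsilon_Q=1$ for every $2$-subgroup $Q$ of $H$. For cyclic $C$, the character $\epsilon_C$ has order at most $2$ and is trivial on the Sylow $2$-subgroup of $C$. Hence it is trivial.

This proves the claim. Lemma 7 now gives $\Pi=\tau_K$, so $\tau_K$ is automorphic. ∎

## 6. Proof of Theorems A and B

Let $K/F$ be quartic, with Galois closure $N$. By Proposition 2(a) and (F1), it suffices to prove $\mathrm{AI}(K/F)$. If $K/F$ has a quadratic subextension, this follows from (F2). If $\operatorname{Gal}(N/F)=A_4$, it is Proposition 5.

In the remaining case, $\operatorname{Gal}(N/F)=S_4$ and $H=\operatorname{Gal}(N/K)=S_3$. We check the hypotheses of Proposition 8. There are three kinds of field $M$ with $K\subsetneq M\subseteq N$.

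1. **$M=N$.** This field is solvable and Galois over both $F$ and $K$, so (F2) applies to both extensions.

2. **$M=N^{A_3}$.** The extension $M/K$ is quadratic, so $\mathrm{BC}_2(M/K)$ holds. Put $E=N^{A_4}$. Then $E/F$ is quadratic, and $M/E$ is quartic with Galois closure $N$ and group $A_4$. So $\mathrm{BC}_2(M/F)$ follows from (F2) and Proposition 5.

3. **$M=N^{\langle t\rangle}$ for a transposition $t\in S_3$.** The extension $M/K$ is cubic, so $\mathrm{BC}_2(M/K)$ holds by Proposition 2. Let $D$ be a Sylow $2$-subgroup of $S_4$ containing $t$, and put $L=N^D$. Then $L/F$ is cubic. Since $D$ is a $2$-group, $M/L$ is a tower of two quadratic extensions. So $\mathrm{BC}_2(M/F)$ follows from Proposition 2 and (F2).

The group $S_3$ is neither cyclic nor a $2$-group. Proposition 8 therefore gives $\mathrm{BC}_2(K/F)$, and Proposition 2(b) gives $\mathrm{AI}(K/F)$. ∎

## 7. Proof of Theorem D

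Quotients of an admissible group $G$ are admissible. So are subgroups, because every chief factor of a subgroup is a subquotient of a chief factor of $G$.

Let $F\subsetneq K\subseteq N$ with $G=\operatorname{Gal}(N/F)$ admissible. We use induction on $|G|$, over all base fields at once.

Let $K_1$ be a minimal field with $F\subsetneq K_1\subseteq K$. Then $\mathrm{BC}_2(K/K_1)$ holds by induction, so we may assume $K=K_1$. We may also replace $N$ by the Galois closure of $K/F$. Now $H=\operatorname{Gal}(N/K)$ is a maximal subgroup of $G$ that contains no nontrivial normal subgroup of $G$.

Let $V$ be a minimal normal subgroup of $G$. It is an elementary abelian $p$-group, and $G=VH$. The subgroups $V\cap H$ and $C_H(V)$ are normal in $G$, so they are trivial. Thus $G=V\rtimes H$, the action of $H$ on $V$ is faithful and irreducible, and $[K:F]=|V|$.

*Suppose $H$ is cyclic.* Then $V\cong\mathbb F_p(\lambda)$, where a generator of $H$ acts as multiplication by $\lambda$. Admissibility leaves only the possibilities
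$$(|V|,|H|)=(p,1),\quad(3,2),\quad(4,3).$$
These are covered by (F2), Proposition 2 and Proposition 5, respectively.

*Suppose $H$ is not cyclic.* We first show that $H$ is not a $2$-group. Assume that it is.

* If $p=2$, then $H$ fixes a nonzero vector of $V$. Irreducibility and faithfulness force $H=1$.
* If $p$ is odd, every element of $H$ acts semisimply, and by admissibility its eigenvalues are $\pm1$. So $H$ has exponent at most $2$ and is abelian. An abelian group with a faithful irreducible representation is cyclic.

Both cases contradict the assumption that $H$ is not cyclic.

Now let $P$ be a proper subgroup of $H$, and put $M=N^P$. Since $|H|<|G|$, the statement $\mathrm{BC}_2(M/K)$ holds by induction. Consider the tower
$$F\subset N^{VP}\subset M .$$
Its first step lies in $N^V/F$, whose group is isomorphic to $H$. Its second step lies in $N/N^{VP}$, whose group is $VP\ne G$. Induction applies to both steps and gives $\mathrm{BC}_2(M/F)$. Proposition 8 completes the proof. ∎

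**Example.** Let $T=C_2^r$ act regularly on $m=2^r$ points. Put
$$G=A_4^m\rtimes T,\qquad H=C_3^m\rtimes T,\qquad V=(C_2^2)^m .$$
The $m$ factors of $V$ are pairwise non-isomorphic irreducible $C_3^m$-modules, and $T$ permutes them transitively. So $V$ is an irreducible $H$-module, and $H$ is maximal in $G$, of index $4^m$.

Elements of $G$ of odd order have order dividing $3$, which gives the admissibility condition for $p=2$. On the chief factors with $p=3$, the group $G$ acts through $T$, which has exponent at most $2$. So $G$ is admissible.

By Shafarevich's theorem on solvable groups, $G$ is a Galois group over every number field. This gives the extensions of degree $4^{2^r}$ mentioned in the introduction.

## 8. Proof of Theorem C

Suppose $\rho$ is imprimitive. If it is induced from a character of a quartic extension, Theorem A applies. Otherwise it is induced from a two-dimensional representation, with solvable image, over a quadratic extension. Then (F3) and (F2) apply.

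For primitive $\rho$ we use two known theorems. Each gives agreement with an automorphic representation at almost all places, and cuspidality then follows from (F1).

* Ramakrishnan [Ra]: $\rho$ is automorphic if its image is solvable and lies in $\mathrm{GO}_4(\mathbb C)$.
* Martin [Ma1]: an irreducible $\rho$ is automorphic if its image lies in $\mathrm{GSp}_4(\mathbb C)$ and its projective image is $C_2^4\rtimes C_5$.

The reduction to these cases is classical group theory, which we include for completeness.

Let $G$ be the image of $\rho$, let $Z$ be its centre, and let $R$ be its Fitting subgroup. By primitivity, every abelian normal subgroup of $G$ consists of scalars. The structure theory of such solvable groups [MaW, §1] gives the following.

* $R/Z$ is abelian, with elementary abelian Sylow subgroups.
* The commutator pairing on $R/Z$ is nondegenerate.
* $B=G/R$ acts faithfully on $R/Z$.

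It follows that $\operatorname{tr}\rho$ vanishes on $R\smallsetminus Z$ and that $|R/Z|=e^2$, where $e\mid4$ is the degree of the constituents of $\rho|_R$.

If $e=1$, then $G=Z$, which is impossible. If $e=2$, then $B\subset S_3$, and the inequality $(\dim\rho)^2\le[G:Z]$ forces $B=S_3$. The preimage $G_0$ of $A_3$ has $[G_0:Z]=12<16$, so $\rho|_{G_0}$ is reducible. Then $\rho$ is induced from $G_0$, contrary to primitivity.

So $e=4$, $R/Z\cong\mathbb F_2^4$, and $B\subset\mathrm{Sp}_4(\mathbb F_2)\cong S_6$.

The commutator subgroup of $R$ is $\{\pm1\}$, so $(\rho\otimes\rho)|_R$ is a sum of characters. Its trace vanishes off $Z$. Hence it contains, exactly once, each of the $16$ characters $\lambda$ of $R$ that extend the character $z\mapsto z^2$ of $Z$.

For such a $\lambda$, define $q_\lambda:R/Z\to\mathbb F_2$ by
$$x^2=(-1)^{q_\lambda(x)}\lambda(x)\cdot I\qquad(x\in R).$$
The map $\lambda\mapsto q_\lambda$ is a $B$-equivariant bijection onto the set of quadratic forms whose polarization is the commutator pairing. The multiplicity of $\lambda$ in $\operatorname{Sym}^2\rho$ minus its multiplicity in $\wedge^2\rho$ is
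$$\frac1{|R|}\sum_{x\in R}\lambda(x)^{-1}\operatorname{tr}(x^2)=\frac14\sum_{x\in R/Z}(-1)^{q_\lambda(x)} .$$
So the ten forms of plus type correspond to lines in $\operatorname{Sym}^2\rho$, and the six forms of minus type correspond to lines in $\wedge^2\rho$.

If $B$ fixes a form, then $G$ preserves the corresponding line. A tensor spanning that line is nondegenerate, because $\rho$ is irreducible. Thus $G\subset\mathrm{GO}_4(\mathbb C)$ if $B$ fixes a form of plus type, and $G\subset\mathrm{GSp}_4(\mathbb C)$ if $B$ fixes a form of minus type.

The group $B$ has no nontrivial normal $2$-subgroup, since the preimage of one would be a nilpotent normal subgroup of $G$ larger than $R$. As $B$ is solvable, one of the following two cases occurs.

*Case 1: $B$ is trivial or has a nontrivial normal $3$-subgroup.* Distinct Sylow $3$-subgroups of $S_6$ intersect trivially, so $B$ normalizes a Sylow $3$-subgroup. The normalizers of these subgroups have order $72$. They are the conjugates of $\mathrm O_4^+(\mathbb F_2)\cong S_3\wr C_2$. So $B$ fixes a form of plus type, and Ramakrishnan's theorem applies.

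*Case 2: $B$ has a normal subgroup of order $5$.* The normalizer of such a subgroup in $S_6$ is $F_{20}=C_5\rtimes C_4$. So $B$ is $C_5$, $D_{10}$ or $F_{20}$. If $B=C_5$, it fixes one of the six forms of minus type, and $G/Z\cong C_2^4\rtimes C_5$. Then Martin's theorem applies. The other two possibilities are the exceptions in the statement. ∎

## References

[AC] J. Arthur and L. Clozel, *Simple algebras, base change, and the advanced theory of the trace formula*, Ann. of Math. Studies 120, 1989.

[AR] M. Asgari and A. Raghuram, *A cuspidality criterion for the exterior square transfer of cusp forms on GL(4)*, arXiv preprint, 2007; Clay Math. Proc. 13 (2011).

[BCDT] C. Breuil, B. Conrad, F. Diamond and R. Taylor, *On the modularity of elliptic curves over $\mathbb Q$: wild 3-adic exercises*, J. Amer. Math. Soc. 14 (2001).

[CPS1] J. Cogdell and I. Piatetski-Shapiro, *Converse theorems for $\mathrm{GL}_n$*, Publ. Math. IHÉS 79 (1994).

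[CPS2] J. Cogdell and I. Piatetski-Shapiro, *Converse theorems for $\mathrm{GL}_n$, II*, J. Reine Angew. Math. 507 (1999).

[Di] L. Dieulefait, *Langlands base change for GL(2)*, Ann. of Math. 176 (2012).

[Ga] W. T. Gan, *Triality and adjoint lifting for GL(3)*, arXiv:2512.08307.

[GS] S. Gelbart and F. Shahidi, *Boundedness of automorphic L-functions in vertical strips*, J. Amer. Math. Soc. 14 (2001).

[He1] G. Henniart, *Sur la fonctorialité, pour GL(4), donnée par le carré extérieur*, Mosc. Math. J. 9 (2009).

[He2] G. Henniart, *Induction automorphe globale pour les corps de nombres*, Bull. Soc. Math. France 140 (2012).

[HT] M. Harris and R. Taylor, *The geometry and cohomology of some simple Shimura varieties*, Ann. of Math. Studies 151, 2001.

[JL] H. Jacquet and R. Langlands, *Automorphic forms on GL(2)*, Lecture Notes in Math. 114, 1970.

[JPSS1] H. Jacquet, I. Piatetski-Shapiro and J. Shalika, *Automorphic forms on GL(3), I, II*, Ann. of Math. 109 (1979).

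[JPSS2] H. Jacquet, I. Piatetski-Shapiro and J. Shalika, *Relèvement cubique non normal*, C. R. Acad. Sci. Paris 292 (1981).

[JPSS3] H. Jacquet, I. Piatetski-Shapiro and J. Shalika, *Rankin–Selberg convolutions*, Amer. J. Math. 105 (1983).

[JS] H. Jacquet and J. Shalika, *On Euler products and the classification of automorphic representations, I, II*, Amer. J. Math. 103 (1981).

[Ki] H. Kim, *Functoriality for the exterior square of $\mathrm{GL}_4$ and the symmetric fourth of $\mathrm{GL}_2$*, J. Amer. Math. Soc. 16 (2003).

[La1] R. Langlands, *Base change for GL(2)*, Ann. of Math. Studies 96, 1980.

[La2] R. Langlands, *On the notion of an automorphic representation*, Proc. Sympos. Pure Math. 33, part 1 (1979).

[Ma1] K. Martin, *A symplectic case of Artin's conjecture*, Math. Res. Lett. 10 (2003); arXiv:math/0301093.

[Ma2] K. Martin, *Modularity of hypertetrahedral representations*, C. R. Math. Acad. Sci. Paris 339 (2004), 99–102.

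[MaW] O. Manz and T. Wolf, *Representations of solvable groups*, London Math. Soc. Lecture Note Ser. 185, 1993.

[MW] C. Mœglin and J.-L. Waldspurger, *Le spectre résiduel de GL(n)*, Ann. Sci. École Norm. Sup. 22 (1989).

[Ra] D. Ramakrishnan, *Modularity of solvable Artin representations of GO(4)-type*, Int. Math. Res. Not. 2002, no. 1.

[Sh] F. Shahidi, *On certain L-functions*, Amer. J. Math. 103 (1981).

[Ta] J. Tate, *Number theoretic background*, Proc. Sympos. Pure Math. 33, part 2 (1979).

[Tu] J. Tunnell, *Artin's conjecture for representations of octahedral type*, Bull. Amer. Math. Soc. 5 (1981).

[Wa] J. Wang, *Strong Artin conjecture for generalized octahedral representations in $\mathrm{GL}_3$*, arXiv:2609.38231.
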